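# Large deviations of the planar matching length at the Ajtai–Komlós–Tusnády scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** The length $M_n$ of an optimal matching between two independent samples of $n$ uniform points in the unit square is of order $\sqrt{n\log n}$. Its deviations are understood when they are much larger than this, because the fine structure of the samples can then be ignored. We determine both tails at the scale of the mean itself, for an arbitrary norm on the plane. For $\theta>1$, the probability that $M_n$ exceeds $\theta$ times its mean decays as a power of $n$. We identify the exponent as the least entropy of a reweighting of the samples that meets a constraint on an effective Kantorovich functional, which is built from the solution of $\det D^2u=u^{-2}$ on the dual unit ball. For the Euclidean norm, the exponent is asymptotic to $\pi(\theta-1)/4$ as $\theta\downarrow1$. For $0<\theta<1$, the probability that $M_n$ is at most $\theta$ times its mean is $\exp(-n^{1-\theta^2+o(1)})$, whatever the norm.

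## 1 Introduction

Matching two samples at least cost is a basic way of comparing them. The resulting statistic appears in empirical process theory, two-sample testing and the average-case analysis of algorithms; see Talagrand (2014) for an account. In the classical version, $X_1,\dots,X_n,Y_1,\dots,Y_n$ are independent and uniform on $\Omega=[0,1]^2$, and
$$M_n=\min_{\varpi}\sum_{i=1}^n\|X_i-Y_{\varpi(i)}\|,$$
where $\varpi$ ranges over permutations. Ajtai, Komlós and Tusnády (1984) proved that $M_n$ is of order $\sqrt{n\log n}$. The logarithm is special to the plane, where all length scales between $n^{-1/2}$ and $1$ contribute equally.

Much is now known about the typical cost. For squared distances, Ambrosio, Stra and Trevisan (2019) proved the leading asymptotics predicted by Caracciolo et al. (2014), and Feng and Mordant (2026) studied the fluctuations on the torus. Exact first-order asymptotics for other costs, asked for by Talagrand (2014, Research Problem 4.3.3), are the subject of recent work by Armegioiu et al. (2026) and Huang et al. (2026).

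Less is known about rare events. Ganesh and O'Connell (2007) obtained large and moderate deviation principles for $M_n$. In the form given by Barthe and O'Connell (2009), the latter reads
$$\log\mathbb P(M_n\ge y)\sim-\frac{y^2}{4Vn},\qquad \sqrt{n\log n}\ll y\ll n,\tag{1.1}$$
where $V$ is the largest variance of a $1$-Lipschitz function on $\Omega$. This range excludes the natural question of how likely $M_n$ is to be twice, or half, its mean. For a relative deviation $\varepsilon$, the bounded differences inequality gives the bound $n^{-\varepsilon^2/C}$ on either side. The recent concentration estimates of D'Achille, Mattesini and Trevisan (2026) concern dimensions three and higher. To our knowledge, neither planar tail of $M_n$ has been determined at the scale of the mean.

Our aim is to determine both. The obstacle is that a large-scale imbalance between the samples now costs about as much to transport as the small-scale noise, and the two costs do not add. In the dual problem, a Lipschitz function that spends part of its slope on the imbalance has less slope left for the noise. In Section 2 we compute this trade-off and record it in an effective Kantorovich functional.

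In Section 3 we minimize entropy under a constraint on that functional, and obtain a large deviation principle with speed $\log n$. We then treat the lower tail, which is stretched exponential. The concentration bound is far from the truth on both sides: the upper exponent is linear in $\varepsilon$, and the lower tail is smaller than every power of $n$.

Several ingredients have precedents. Building transports and Lipschitz test functions one scale at a time goes back to Ajtai, Komlós and Tusnády (1984). The evaluation of quadratic costs by spectral sums is due to Caracciolo et al. (2014) and Ambrosio, Stra and Trevisan (2019). Pairs of cell problems with fixed and free boundary values are standard in homogenization (Dal Maso and Modica, 1986; Armstrong and Smart, 2016), and have counterparts in matching (Barthe and Bordenave, 2013). Our argument also yields the limit of $\mathbb EM_n/\sqrt{n\log n}$. In view of Armegioiu et al. (2026) and Huang et al. (2026), we claim no novelty for that limit or for the general strategy of optimizing scale by scale. Our proofs do not use their results.

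## 2 The effective Kantorovich functional

Fix a norm $\|\cdot\|$ on $\mathbb R^2$, with dual unit ball $B=\{p:p\cdot x\le\|x\|\text{ for all }x\}$. We write $|\cdot|$ for Euclidean length and for area, and $\|\cdot\|_q$ for $L^q$ norms. All constants may depend on the norm. For a convex set $O$, let $\mathrm{Lip}(O)$ be the set of Lipschitz functions on $O$ with $\nabla g\in B$ almost everywhere. Let $L^2_0$ be the mean-zero subspace of $L^2(\Omega)$, and put $\mathbb G=\mathrm{Lip}(\Omega)\cap L^2_0$. Kantorovich duality gives
$$M_n=\sup_{g\in\mathbb G}\langle\nu,g\rangle,\qquad \nu=\sum_{i=1}^n(\delta_{X_i}-\delta_{Y_i}).$$
Throughout, we use the normalizations
$$t_k=\frac{\log k}{4\pi},\qquad a_n=\sqrt{2nt_n}=\sqrt{\frac{n\log n}{2\pi}}.$$

There is a unique concave function $u\in C(B)$, positive and $C^\infty$ in the interior of $B$, such that
$$\det D^2u=u^{-2}\ \text{ in }\operatorname{int}B,\qquad u=0\ \text{ on }\partial B.\tag{2.1}$$
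This holds on every bounded convex domain; see Le (2022), which extends Cheng and Yau (1977). The matrix $D^2u$ is negative definite in the interior. By uniqueness $u$ is even, so
$$c:=u(0)=\max_Bu.$$
For the Euclidean norm, $u$ is radial and (2.1) becomes $u'u''=r/u^2$, with $u'(0)=0$ and $u(1)=0$.

**Definition 1.** The *effective Kantorovich functional* is
$$\mathcal L(f)=\sup_{g\in\mathbb G}\int_\Omega\{fg+u(\nabla g)\},\qquad f\in L^2_0 .$$

Without the second term, this is the cost of transporting $f_+$ to $f_-$. The second term is the amount that a test function of average slope $\nabla g$ can still gain from the noise. We now make this precise.

### 2.1 A cell formula

Let $\Delta$ be the triangle of area one with vertices $(0,0)$, $(\sqrt2,0)$ and $(0,\sqrt2)$. Given independent uniform points $Z_1,\dots,Z_k$ in $\Delta$ and deterministic signs $\sigma_l=\pm1$, put
$$\zeta=k^{-1/2}\sum_{l=1}^k\sigma_l(\delta_{Z_l}-dx).$$
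For $j\in\mathbb R^2$ and $p\in B$, define
$$N(j)=\sup_{g\in\mathrm{Lip}(\Delta)}\Big\{\int_\Delta j\cdot\nabla g+\langle\zeta,g\rangle\Big\},$$
$$D(p)=\sup\big\{\langle\zeta,\varphi\rangle:\ \varphi\text{ Lipschitz},\ \varphi|_{\partial\Delta}=0,\ p+\nabla\varphi\in B\text{ a.e.}\big\}.$$

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $k\ge1$, all signs, all $j\in\mathbb R^2$ and all $p\in B$,*
$$\mathbb EN(j)\le\max_{p'\in B}\{p'\cdot j+\sqrt{t_k}\,u(p')\}+\varepsilon\sqrt{t_k}+C_\varepsilon,\tag{2.2}$$
$$\mathbb ED(p)\ge\sqrt{t_k}\,u(p)-\varepsilon\sqrt{t_k}-C_\varepsilon.\tag{2.3}$$

The proof is in Section S1 of the supplementary material. Since $\mathbb EN(j)\ge p\cdot j+\mathbb ED(p)$, the two bounds match to leading order. The mean of $M_n$ involves only the case $j=p=0$. Its upper tail depends on the whole function $u$.

## 3 Deviations at the scale of the mean

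### 3.1 The upper tail

Suppose that the two samples are drawn from the densities $1\pm a_nf/(2n)$, with $f\in L^2_0$ bounded. Then $\nu$ has mean $a_nf$, and the relative entropy with respect to uniform sampling is asymptotic to $t_n\|f\|_2^2/2$. This leads to the constrained problem
$$I(x)=\min\big\{\tfrac12\|f\|_2^2:\ f\in L^2_0,\ \mathcal L(f)\ge x\big\},\qquad x\ge c.\tag{3.1}$$
Set $I(x)=\infty$ for $x<c$, and let $\mathcal F_x$ be the set of minimizers in (3.1).

Divide $\Omega$ into $K^2$ equal squares, and cut each along its diagonal parallel to the hypotenuse of $\Delta$. Call this triangulation $\mathcal T_K$. Let $Q_K$ replace a function or a signed measure by its average density on each triangle. Finally, put
$$A_0=-D^2u(0),\qquad \lambda_1=\inf_{g\in H^1(\Omega)\cap L^2_0,\ \|g\|_2=1}\int_\Omega\nabla g\cdot A_0\nabla g,\qquad V=\max_{g\in\mathbb G}\|g\|_2^2 .$$

**Theorem 2.** *We have $\mathbb EM_n\sim ca_n$, and the following hold.*

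*(a) The sequence $M_n/a_n$ satisfies the large deviation principle with speed $t_n$ and good rate function $I$. On $[c,\infty)$, the function $I$ is continuous and strictly increasing, with $I(c)=0$ and*
$$I(x)=\inf_{g\in\mathbb G\setminus\{0\}}\frac{\big(x-\int_\Omega u(\nabla g)\big)^2}{2\|g\|_2^2}.\tag{3.2}$$
*In particular, for every $\theta>1$,*
$$\mathbb P(M_n\ge\theta\,\mathbb EM_n)=n^{-I(\theta c)/(4\pi)+o(1)}.$$

*(b) As $x\downarrow c$, $I(x)\sim\lambda_1(x-c)$. As $x\to\infty$, $I(x)\sim x^2/(2V)$.*

*(c) Let $x>c$ and let $K_0$ be a power of two. Conditionally on $M_n\ge xa_n$, the $L^2$ distance from $Q_{K_0}\nu/a_n$ to $Q_{K_0}\mathcal F_x$ tends to zero in probability.*

We prove the theorem in Section S2 and comment on it here. For large $x$, part (b) agrees with (1.1), so the theorem joins the moderate deviation regime to the typical one.

Near the mean, the answer is explicit for every norm that is invariant under a quarter turn, including all $\ell^q$ norms. In that case $A_0$ is a multiple of the identity, and (2.1) forces $A_0=c^{-1}\mathrm{Id}$. Hence $\lambda_1=\pi^2/c$, and
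$$\frac{I(\theta c)}{4\pi}\sim\frac\pi4(\theta-1)\qquad\text{as }\theta\downarrow1 .$$
Part (c) says that an unusually long matching is caused by a macroscopic imbalance which solves (3.1).

### 3.2 The lower tail

Since $\mathcal L(f)\ge c$ for all $f$, no macroscopic reweighting shortens the matching at first order. A short matching requires the samples to agree over a whole range of scales, and this is far more expensive.

**Theorem 3.** *Suppose that $q_n\to\infty$ and $\limsup_n\log q_n/\log n<1$. Then*
$$\mathbb P\Big(M_n\le c\sqrt{\frac{n\log q_n}{2\pi}}\Big)=\exp\big(-n\,q_n^{-1+o(1)}\big).$$
*In particular, for every $0<\theta<1$,*
$$\mathbb P(M_n\le\theta\,\mathbb EM_n)=\exp\big(-n^{1-\theta^2+o(1)}\big).$$

The proof is also in Section S2. It shows that, at this precision, an optimal way to shorten the matching is to make the two samples balance in cells containing $q_n^{1+o(1)}$ points each.

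## 4 Discussion

Theorems 2 and 3 give the two tail exponents of $M_n$ at the scale of its mean. The upper tail is produced by the largest scales, while the remaining scales enter through $u$. The lower tail is produced by suppressing all scales above a polynomially small one, and its exponent does not depend on the norm.

Theorem 3 identifies the logarithm of the probability only up to a factor $q_n^{o(1)}$. A finer statement would need a quantitative form of Theorem 1. We have also not treated higher powers of the distance or non-uniform densities.

---

# Supplementary material

Section S1 proves Theorem 1, and Section S2 proves Theorems 2 and 3. The lemmas they use are proved in Sections S3 and S4, respectively. Throughout, we write
$$\ell(z)=\max_{p\in B}\{p\cdot z+u(p)\}.$$
Since $u$ is concave and continuous, $\inf_z\{\ell(z)-p\cdot z\}=u(p)$ for $p\in B$.

## S1 Proof of Theorem 1

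### S1.1 Preliminaries

We have $D(p)\ge0$ and $N(j)\le\max_{p\in B}p\cdot j+C\sqrt k$, so it suffices to treat large $k$. Fix $\delta\in(0,1/4)$ and an integer $m\ge3$. Constants $C_\delta$ may depend on $\delta$, and constants $C_*$ on both $\delta$ and $m$. Put
$$t=t_k,\qquad \tau=\frac{\log m^2}{4\pi},\qquad h=\frac\tau t,\qquad R=\lfloor 1/h\rfloor,\qquad s_i=1-ih .$$
Take $k$ so large that $h\le\delta$. Note that $1\le km^{-2R}<m^2$ and $0\le s_R<h$.

**The value function.** Let $U(s,p)=\sqrt s\,u(p)$. For $s>0$ and $p\in\operatorname{int}B$, equation (2.1) gives
$$\partial_sU=\tfrac12\big(\det(-D_p^2U)\big)^{-1/2}.\tag{S.1}$$

**The partitions.** Let $\mathcal P_0=\{\Delta\}$. Obtain $\mathcal P_{i+1}$ by cutting each triangle of $\mathcal P_i$ into $m^2$ congruent triangles, using lines parallel to its sides. Let $\Pi_i$ denote averaging on $\mathcal P_i$, and put $\xi_i=\Pi_{i+1}\zeta-\Pi_i\zeta$. We have $\Pi_0\zeta=0$, and the triangles of $\mathcal P_R$ have diameter $2m^{-R}$. Therefore
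$$\Big|\langle\zeta,g\rangle-\sum_{i<R}\int_\Delta\xi_ig\Big|\le C\sqrt k\,m^{-R}\le Cm,\qquad g\in\mathrm{Lip}(\Delta).\tag{S.2}$$

Each $T\in\mathcal P_i$ is the image of $\Delta$ under a map $\iota_T(y)=x_T+\mu_Ty$ with $\mu_T=\pm m^{-i}$. For a function $g$ on $T$, put $g^T=\mu_T^{-1}g\circ\iota_T$. Put also $\eta_T=\mu_T\,\xi_i\circ\iota_T$. Then
$$\nabla g^T=(\nabla g)\circ\iota_T,\qquad \int_T\xi_ig=|T|\int_\Delta\eta_Tg^T.\tag{S.3}$$
The function $\eta_T$ lies in the space $H\subset L^2(\Delta)$ of mean-zero functions that are constant on each triangle of $\mathcal P_1$. This space has dimension $m^2-1$.

**The noise.** Let $\mathcal G_i$ be the finite $\sigma$-field recording which triangle of $\mathcal P_i$ contains each $Z_l$. For $T\in\mathcal P_i$, let $\rho_T$ be the number of points in $T$ divided by $k|T|$. Then
$$\eta_T=\pm(k|T|)^{-1/2}\sum_{l:\,Z_l\in T}\sigma_l\,(m^2\mathbf 1_{T_l}-1),$$
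where, given $\mathcal G_i$, the $T_l$ are independent and uniform in $\mathcal P_1$. Thus, given $\mathcal G_i$, the vector $\eta_T$ is centered, has covariance $\rho_T\,\mathrm{Id}_H$, and has fourth moment at most $C_*\rho_T^2$. In particular, for a $\mathcal G_i$-measurable quadratic form $\mathcal Q$ on $H$,
$$\mathbb E[\mathcal Q(\eta_T)\mid\mathcal G_i]=\rho_T\sum_e\mathcal Q(e),\tag{S.4}$$
where $e$ runs over an orthonormal basis of $H$.

For $i\le R$ we have $\mathbb E(\rho_T-1)^2\le(k|T|)^{-1}\le m^{-2(R-i)}$, and hence $\mathbb E\|\eta_T\|_2^4\le C_*$. Define
$$\chi_T=t^{-1}|\rho_T-1|+t^{-3/2}\big(1+\mathbb E[\|\eta_T\|_2^3\mid\mathcal G_i]\big).$$
Since $\sum_{i<R}m^{-(R-i)}\le1$ and $R\le t/\tau$,
$$\sum_{i<R}\sum_{T\in\mathcal P_i}|T|\,\mathbb E\chi_T\le C_*t^{-1/2}.\tag{S.5}$$

### S1.2 Proof of the two bounds

We construct a flux for (2.2) and a test function for (2.3). In each case, the increment on a triangle solves a linear problem whose coefficients depend only on the coarser scales. Lemma S1 supplies the solution operators $F_A$ and $\Phi_A$, together with an error $\omega_m$. The matrices $A$ below lie in a compact set that depends only on $\delta$, so $\omega_m\to0$ as $m\to\infty$ with $\delta$ fixed.

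**Part 1 (the flux).** On $[0,1]\times B$, define
$$\bar U(s,p)=(1+\delta)\,U\Big(s+\delta,\frac p{1+\delta}\Big).$$
This function is positive, smooth up to the boundary and uniformly concave in $p$. It also satisfies (S.1). Let
$$L(s,z)=\max_{p\in B}\{p\cdot z+\bar U(s,p)\}.$$
Write $p(s,z)$ for the maximizer, and put $A(s,z)=-D_p^2\bar U(s,p(s,z))$.

Start from $J_0=j/\sqrt t$. Suppose that $J_i$ is $\mathcal G_i$-measurable and constant on each $T\in\mathcal P_i$. On such a triangle, put $A=A(s_i,J_i)$ and
$$v_i=t^{-1/2}(F_A\eta_T)\circ\iota_T^{-1},\qquad J_{i+1}=J_i+\Pi_{i+1}v_i .$$
By (S.3) and Lemma S1(a),
$$\int_\Delta\xi_ig=\sqrt t\int_\Delta v_i\cdot\nabla g\qquad\text{for every Lipschitz }g.\tag{S.6}$$

Apply Lemma S2 on $T$ with $q=\Pi_{i+1}v_i$, for which $|q|\le C_*t^{-1/2}\|\eta_T\|_2$. The term linear in $q$ has conditional mean zero. By Jensen's inequality, (S.4) and Lemma S1(a), the average of $q\cdot A^{-1}q$ over $T$ has conditional mean at most $h\rho_T\{(\det A)^{-1/2}+\omega_m\}$. It follows that
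$$\mathbb E\Big[\frac1{|T|}\int_TL(s_{i+1},J_{i+1})\,\Big|\,\mathcal G_i\Big]\le L(s_i,J_i)+h\omega_m+C_*\chi_T .$$
Sum over $T$ with weights $|T|$, and then over $i<R$. By (S.5),
$$\mathbb E\int_\Delta L(s_R,J_R)\le L(1,J_0)+\omega_m+C_*t^{-1/2}.\tag{S.7}$$

Let $W=\sum_{i<R}(v_i-\Pi_{i+1}v_i)$. At almost every point of $\Delta$, the summands are martingale differences. By (S.4) and the last assertion of Lemma S1(a),
$$\mathbb E\|W\|_2^2\le C_\delta R/t\le C_\delta/\tau .$$

For $g\in\mathrm{Lip}(\Delta)$ we have $J_R\cdot\nabla g\le L(s_R,J_R)$, because $\bar U\ge0$. Thus (S.2) and (S.6) give
$$N(j)\le\sqrt t\,\Big\{\int_\Delta L(s_R,J_R)+C\|W\|_2\Big\}+Cm .$$
Taking expectations and using (S.7),
$$\frac{\mathbb EN(j)}{\sqrt t}\le\ell(j/\sqrt t)+\max_B|\bar U(1,\cdot)-u|+\omega_m+C_\delta\tau^{-1/2}+C_*t^{-1/2}.$$
Choosing first $\delta$ small and then $m$ large proves (2.2).

**Part 2 (the test function).** Start from $P_0=p$. Suppose that $P_i$ is $\mathcal G_i$-measurable and constant on each $T\in\mathcal P_i$. Call $T$ *active* if $s_i\ge2\delta$ and $P_i\in(1-2\delta)B$ on $T$. On an active triangle, put $A=-D_p^2U(s_i,P_i)$ and define $\varphi_i$ by
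$$\varphi_i^T=t^{-1/2}\,\Phi_A\eta_T\;\mathbf 1_{E_T},\qquad E_T=\{t^{-1/2}\nabla\Phi_A\eta_T\in\delta B\text{ a.e. on }\Delta\}.$$
Put $\varphi_i=0$ on inactive triangles, and let $P_{i+1}=P_i+\nabla\varphi_i$.

Each $\varphi_i$ vanishes on the edges of $\mathcal P_i$ and is affine on the triangles of $\mathcal P_{i+1}$. Moreover, $P_i\in B$ for all $i$. Hence $\sum_{i<R}\varphi_i$ is admissible for $D(p)$. If $E_T$ fails then $\|\eta_T\|_2\ge\sqrt t/C_*$, so
$$\mathbf 1_{E_T^c}\le C_*t^{-1/2}\|\eta_T\|_2.\tag{S.8}$$

On an active triangle, expand $U$ around $(s_i,P_i)$. All arguments lie in $[\delta,1]\times(1-\delta)B$, where $U$ is smooth. The term linear in $\nabla\varphi_i$ integrates to zero over $T$. Using (S.1) and (S.3), and removing the indicator by (S.8), we obtain
$$
\begin{aligned}
&\frac1{|T|}\int_T\Big\{t^{-1/2}\xi_i\varphi_i+U(s_{i+1},P_{i+1})-U(s_i,P_i)\Big\}\\
&\quad\ge\frac1{2t}\int_\Delta\big(2\eta_T\Phi_A\eta_T-\nabla\Phi_A\eta_T\cdot A\nabla\Phi_A\eta_T\big)-\frac h2(\det A)^{-1/2}-C_*t^{-3/2}\big(1+\|\eta_T\|_2^3\big).
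\end{aligned}
$$
By (S.4) and Lemma S1(b), the right side has conditional mean at least $-h\omega_m-C_*\chi_T$.

Descendants of inactive triangles are inactive, and every triangle of level $R$ is inactive. Let $i_*(x)$ be the first level at which the triangle containing $x$ is inactive. Then
$$U(s_{i_*},P_{i_*})\le\gamma(\delta):=\max\Big\{c\sqrt{2\delta},\ \sup_{B\setminus(1-2\delta)B}u\Big\},$$
and $\gamma(\delta)\to0$ as $\delta\to0$. Summing over active triangles, the terms involving $U$ telescope. By (S.5),
$$t^{-1/2}\sum_{i<R}\mathbb E\int_\Delta\xi_i\varphi_i\ge u(p)-\gamma(\delta)-\omega_m-C_*t^{-1/2}.\tag{S.9}$$

It remains to replace $\xi_i$ by $\zeta=\Pi_i\zeta+\xi_i+(\zeta-\Pi_{i+1}\zeta)$. Since $\varphi_i$ is $\mathcal G_{i+1}$-measurable, $\mathbb E\langle\zeta-\Pi_{i+1}\zeta,\varphi_i\rangle=0$. Let $\tilde\varphi_i$ be defined like $\varphi_i$, but without the indicators. It is centered given $\mathcal G_i$, so $\mathbb E\int(\Pi_i\zeta)\tilde\varphi_i=0$. By (S.8) and the fourth moment bound,
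$$\mathbb E\|\varphi_i-\tilde\varphi_i\|_2^2\le C_*m^{-2i}t^{-2}.$$
As $\mathbb E\|\Pi_i\zeta\|_2^2=m^{2i}-1$, the Cauchy–Schwarz inequality gives $|\mathbb E\int(\Pi_i\zeta)\varphi_i|\le C_*/t$. These errors sum to at most $C_*$. Hence (S.9) yields
$$\mathbb ED(p)\ge\sqrt t\,\{u(p)-\gamma(\delta)-\omega_m\}-C_* .$$
Choosing $\delta$ small and then $m$ large proves (2.3). ∎

## S2 Proofs of Theorems 2 and 3

### S2.1 Preliminaries

The $2K^2$ triangles of $\mathcal T_K$ have area $\alpha=1/(2K^2)$. Let $\mathcal H$ be the $\sigma$-field recording which triangle contains each of the $2n$ points. Let $k_T$ be the total number of points in $T$. Its mean is $\kappa=n/K^2$, which we assume to be at least $3$. Put
$$b=\sqrt{2nt_\kappa},\qquad \hat f=\frac{Q_K\nu}b,\qquad \Theta=\sum_{T\in\mathcal T_K}\alpha\Big|\frac{k_T}\kappa-1\Big|.$$
Let $\mathbb G_K$ consist of the functions in $\mathbb G$ that are affine on each triangle, and define
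$$\mathcal L_K^-(f)=\sup_{g\in\mathbb G_K}\int_\Omega\{fg+u(\nabla g)\},\qquad \mathcal L_K^+(f)=\sup_{g\in\mathbb G}\int_\Omega\{fg+u(Q_K\nabla g)\}.$$
Both lie between $c$ and $c+C\|f\|_1$. Lemma S3 shows that, for every $\varepsilon\in(0,1]$,
$$\mathcal L_K^-(\hat f)-\frac{C\|\hat f\|_1}K-\mathcal E\ \le\ \frac{\mathbb E[M_n\mid\mathcal H]}b\ \le\ \mathcal L_K^+(\hat f)+\mathcal E,\qquad \mathcal E=\varepsilon+C\Theta+C_\varepsilon t_\kappa^{-1/2},\tag{S.10}$$
with constants independent of $n$ and $K$.

We also use the inequality of McDiarmid (1989). If a function of independent variables changes by at most $d_i$ when its $i$th argument changes, then it exceeds its mean by $y$ with probability at most $\exp(-2y^2/\sum_id_i^2)$. Given $\mathcal H$, the points are independent, and moving one within its triangle changes $M_n$ by at most $C/K$. Therefore
$$\mathbb P\big(|M_n-\mathbb E[M_n\mid\mathcal H]|\ge\delta b\ \big|\ \mathcal H\big)\le2\exp(-\delta^2K^2t_\kappa/C).\tag{S.11}$$

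For $K=1$ we have $b=a_n$, $\mathbb E\|\hat f\|_1\to0$ and $\mathbb E\Theta\to0$. Taking expectations in (S.10) and letting $\varepsilon\to0$ gives $\mathbb EM_n\sim ca_n$.

### S2.2 Proof of Theorem 2

**Step 1 (the rate function).** By Lemma S4, $\mathcal L$ is continuous along weakly convergent sequences in $L^2_0$. We may therefore define
$$\Psi(r)=\max_{\|f\|_2\le r}\mathcal L(f)=\sup_{g\in\mathbb G}\Big\{r\|g\|_2+\int_\Omega u(\nabla g)\Big\},\qquad r\ge0 .$$
This function is convex and Lipschitz, with $\Psi(0)=c$ and $r\sqrt V\le\Psi(r)\le c+r\sqrt V$. We claim that
$$\Psi(r)=c+\frac{r^2}{2\lambda_1}+o(r^2)\qquad\text{as }r\downarrow0.\tag{S.12}$$

Let $g\in L^2_0$ be smooth up to the boundary, with $\|g\|_2=1$, and put $\lambda=\int\nabla g\cdot A_0\nabla g$. For small $r$, the function $rg/\lambda$ lies in $\mathbb G$ and gives $\Psi(r)\ge c+r^2/(2\lambda)-O(r^3)$. Since $\lambda$ can be arbitrarily close to $\lambda_1$, the lower bound in (S.12) follows.

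For the upper bound, note that
$$\ell(z)\le c+\tfrac12z\cdot A_0^{-1}z+C|z|^3\qquad\text{for all }z.$$
Near zero this is the Taylor expansion of $\ell$, whose maximizer solves $z+\nabla u(p)=0$. Elsewhere it follows from $\ell(z)\le c+C|z|$. Given $f\in L^2_0$ with $\|f\|_2\le r$, solve $-\operatorname{div}(A_0\nabla w)=f$ in $\Omega$ with zero conormal derivative, and put $z=A_0\nabla w$. Then $\int fg=\int z\cdot\nabla g$ for all $g\in\mathbb G$, so $\mathcal L(f)\le\int\ell(z)$. Moreover, $\int z\cdot A_0^{-1}z\le r^2/\lambda_1$, and $\|z\|_3\le Cr$ by (S.15) and the Sobolev inequality. This proves (S.12).

By convexity, $\Psi$ is thus an increasing bijection from $[0,\infty)$ to $[c,\infty)$, and
$$I(x)=\tfrac12\Psi^{-1}(x)^2 .$$
For $x\ge c$, the inequality $\Psi(r)\le x$ holds exactly when $r\|g\|_2\le x-\int u(\nabla g)$ for all $g\in\mathbb G\setminus\{0\}$. This gives (3.2). The other stated properties of $I$, including part (b), follow from those of $\Psi$.

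**Step 2 (the upper bound).** In the remaining steps $K$ is a fixed power of two and $n\to\infty$. Then $b\le a_n$, $b/a_n\to1$ and $t_\kappa/t_n\to1$. The vectors $Q_K(\delta_{X_i}-\delta_{Y_i})/\sqrt2$ are independent, identically distributed, bounded and centered, with identity covariance on $Q_KL^2_0$. By the finite-dimensional moderate deviation principle (Dembo and Zeitouni, 1998, Theorem 3.7.1), $\hat f$ satisfies the large deviation principle on that space with speed $t_n$ and rate $\|f\|_2^2/2$. Given $\delta\in(0,1)$, take $\varepsilon=\delta/3$ in (S.10). By Hoeffding's inequality, $\mathbb P(\mathcal E>\delta)$ decays exponentially in $n$.

Fix $x>c$ and $r>0$. By Lemma S4, for large $K$ we have $\mathcal L_K^+\le\mathcal L+\delta$ on the ball of radius $r$. Enlarge $K$ so that $\delta^2K^2/C>r^2/2$ in (S.11). If $\|\hat f\|_2\le r$, $\mathcal L(\hat f)<x-3\delta$ and $\mathcal E\le\delta$, then $\mathbb E[M_n\mid\mathcal H]\le(x-\delta)b$. Consequently,
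$$\limsup_n\frac1{t_n}\log\mathbb P\big(M_n\ge xa_n,\ \hat f\notin\mathcal S_{r,\delta}\big)\le-\frac{r^2}2,\tag{S.13}$$
where
$$\mathcal S_{r,\delta}=\{f\in L^2_0:\ \|f\|_2\le r,\ \mathcal L(f)\ge x-3\delta\}.$$
If $r<\Psi^{-1}(x)$ and $\delta$ is small, this set is empty. Letting $r\uparrow\Psi^{-1}(x)$ gives $\limsup_n t_n^{-1}\log\mathbb P(M_n\ge xa_n)\le-I(x)$.

**Step 3 (the lower bound).** Let $r>\Psi^{-1}(x)$. Choose $f_0\in L^2_0$ and $\delta\in(0,1)$ with $\|f_0\|_2\le r$ and $\mathcal L(f_0)>x+4\delta$. We have $Q_Kf_0\to f_0$ in $L^2$. By Lemma S4, for large $K$ the open set
$$\mathcal O=\{f\in Q_KL^2_0:\ \mathcal L_K^-(f)-C\|f\|_1/K>x+3\delta\}$$
therefore contains $Q_Kf_0$. Hence
$$\mathbb P(\hat f\in\mathcal O,\ \mathcal E\le\delta)\ge\exp\{-t_n(r^2/2+o(1))\}.$$
On this event, (S.10) and (S.11) show that $M_n\ge(x+\delta)b\ge xa_n$ with conditional probability tending to one. Letting $r\downarrow\Psi^{-1}(x)$ and using Step 2, we conclude that
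$$\lim_n\frac1{t_n}\log\mathbb P(M_n\ge xa_n)=-I(x),\qquad x>c.\tag{S.14}$$

Theorem 3, whose proof does not use this subsection, gives $t_n^{-1}\log\mathbb P(M_n\le xa_n)\to-\infty$ for $x<c$. These two tail estimates give the upper bound for closed sets, and show that $M_n/a_n\to c$ in probability. Since $I$ is strictly increasing, subtracting two instances of (S.14) shows that each interval $[x,x')\subset(c,\infty)$ has rate $I(x)$. This gives the lower bound for open sets. The last assertion of (a) follows from $\mathbb EM_n\sim ca_n$ and the continuity of $I$.

**Step 4 (conditioning).** Let $r=\Psi^{-1}(x)+\delta$ and take $K\ge K_0$ as in Step 2. By (S.13) and (S.14), the conditional probability of $\hat f\in\mathcal S_{r,\delta}$ given $M_n\ge xa_n$ tends to one. As $\delta\downarrow0$, every weak limit of elements of $\mathcal S_{r,\delta}$ belongs to $\mathcal F_x$. Since $Q_{K_0}$ has finite rank, $Q_{K_0}\mathcal S_{r,\delta}$ lies in any prescribed neighborhood of $Q_{K_0}\mathcal F_x$ once $\delta$ is small. Part (c) follows because $Q_{K_0}\hat f=Q_{K_0}\nu/b$ and $b/a_n\to1$. ∎

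### S2.3 Proof of Theorem 3

Write $y_n=c\sqrt{n\log q_n/(2\pi)}$. Fix $\delta\in(0,1)$ so small that $n/q_n^{1+\delta}\to\infty$.

**Part 1 (the upper bound).** Take $K=\lfloor(n/q_n^{1+\delta})^{1/2}\rfloor$. Then $\kappa\sim q_n^{1+\delta}$ and $y_n/b\to c/\sqrt{1+\delta}$. Consider the two sums
$$\sum_T|\nu(T)|=b\|\hat f\|_1,\qquad \sum_T|k_T-\kappa|=2n\Theta .$$
Each has mean at most $2K^2\sqrt\kappa=2K\sqrt n$, and changes by at most $2$ when one point moves. By McDiarmid's inequality, both are at most $4K\sqrt n$ outside an event of probability $2e^{-K^2}$. In that case
$$\|\hat f\|_1/K\le4(2t_\kappa)^{-1/2}\to0,\qquad \Theta\le2\kappa^{-1/2}\to0 .$$
Since $\mathcal L_K^-\ge c$ and $\varepsilon$ is arbitrary, (S.10) then gives $\mathbb E[M_n\mid\mathcal H]\ge(c-o(1))b$. As $t_\kappa\to\infty$, (S.11) yields, for large $n$,
$$\mathbb P(M_n\le y_n)\le4e^{-K^2}\le\exp(-n\,q_n^{-1-2\delta}).$$

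**Part 2 (the lower bound).** Take $K=\lfloor(n/q_n^{1-\delta})^{1/2}\rfloor$. Then $\kappa\sim q_n^{1-\delta}$ and $y_n/b\to c/\sqrt{1-\delta}$. Choose integers $n_T\in\{\lfloor\kappa/2\rfloor,\lceil\kappa/2\rceil\}$ with sum $n$. Let $E$ be the event that every $T$ contains exactly $n_T$ points of each sample.

A multinomial vector is a vector of independent Poisson variables conditioned on its sum. Hence, by Stirling's formula,
$$\mathbb P(E)\ge\prod_T\mathbb P\big(\mathrm{Poisson}(\kappa/2)=n_T\big)^2\ge\exp(-CK^2\log\kappa).$$
On $E$ we have $\hat f=0$ and $\Theta\le2/\kappa$, so (S.10) gives $\mathbb E[M_n\mid\mathcal H]\le(c+o(1))b$. By (S.11), $\mathbb P(M_n\le y_n\mid E)\to1$. Thus, for large $n$,
$$\mathbb P(M_n\le y_n)\ge\exp(-n\,q_n^{-1+2\delta}).$$

Since $\delta$ is arbitrarily small, the first assertion follows. For the second, define $q_n$ by $y_n=\theta\,\mathbb EM_n$. Then $\mathbb EM_n\sim ca_n$ gives $q_n=n^{\theta^2+o(1)}$. ∎

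## S3 Auxiliary results for the proof of Theorem 1

Let $\mathcal A$ be a compact set of symmetric positive definite $2\times2$ matrices. Let $S$ be the space of continuous functions on $\Delta$ that are affine on each triangle of $\mathcal P_1$ and vanish on $\partial\Delta$. Its dimension is at most $m^2$. We use three classical facts about $-\operatorname{div}(A\nabla)$, for $A\in\mathcal A$, with Dirichlet or conormal Neumann boundary conditions. The first two reduce to the Laplacian by a linear change of variables.

* On a fixed convex polygon, weak solutions of $-\operatorname{div}(A\nabla w)=f$ satisfy
$$\|D^2w\|_2\le C\|f\|_2,\tag{S.15}$$
with $C$ depending only on $\mathcal A$ and the polygon (Grisvard, 1985, Chapter 3).
* By Weyl's law, the $i$th positive eigenvalue on $\Delta$ is asymptotic to $4\pi i\sqrt{\det A}$. This is uniform over $\mathcal A$. Indeed, by the min–max principle, $A\le(1+\varepsilon)A'$ implies the same inequality between the eigenvalues, so one may pass to a finite net.
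* For $w\in H^2(\Delta)\cap H^1_0(\Delta)$, the nodal interpolant $\psi\in S$ satisfies $\|\nabla(w-\psi)\|_2\le Cm^{-1}\|D^2w\|_2$ (Ciarlet, 1978, Chapter 3).

**Lemma S1.** *There are a constant $C$ and a positive sequence $\omega_m\to0$, depending only on $\mathcal A$, with the following property. For every $A\in\mathcal A$ there are linear maps $F_A:H\to L^2(\Delta;\mathbb R^2)$ and $\Phi_A:H\to S\subset H^1_0(\Delta)$, of norm at most $C$, such that (a) and (b) hold. The sums run over an orthonormal basis of $H$.*

*(a) For $\eta\in H$ and Lipschitz $g$, we have $\int F_A\eta\cdot\nabla g=\int\eta g$. Moreover,*
$$\sum_e\int_\Delta F_Ae\cdot A^{-1}F_Ae\le\tau\{(\det A)^{-1/2}+\omega_m\},\qquad \sum_e\|F_Ae-\Pi_1F_Ae\|_2^2\le C .$$

*(b) We have*
$$\sum_e\int_\Delta\big(2e\,\Phi_Ae-\nabla\Phi_Ae\cdot A\nabla\Phi_Ae\big)\ge\tau\{(\det A)^{-1/2}-\omega_m\}.$$

*Proof.* (a) Let $G_N$ be the inverse of the Neumann operator on mean-zero functions, and put $F_A\eta=A\nabla G_N\eta$. The identity is the weak formulation of the Neumann problem. The first sum equals $\sum_e\langle e,G_Ne\rangle$, which is at most the sum of the $m^2-1$ largest eigenvalues of $G_N$. By Weyl's law, that sum is $\tau\{(\det A)^{-1/2}+o(1)\}$. The Poincaré inequality on the triangles of $\mathcal P_1$ and (S.15) give $\|F_Ae-\Pi_1F_Ae\|_2\le C/m$, which bounds the second sum.

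(b) Let $G_D$ be the inverse of the Dirichlet operator. Choose a basis $(\psi_l)$ of $S$ that is orthonormal for the form $\int\nabla\psi\cdot A\nabla\psi'$. For $f\in L^2(\Delta)$, put
$$\Phi_Af=\sum_l\langle f,\psi_l\rangle\psi_l .$$
This is the orthogonal projection of $G_Df$ onto $S$ for that form. By the interpolation estimate and (S.15),
$$0\le\langle f,G_Df\rangle-\langle f,\Phi_Af\rangle=\min_{\psi\in S}\int_\Delta\nabla(G_Df-\psi)\cdot A\nabla(G_Df-\psi)\le Cm^{-2}\|f\|_2^2 .$$
Apply this to the first $m^2$ Dirichlet eigenfunctions. Since $\Phi_A$ is positive semidefinite on $L^2(\Delta)$, Weyl's law gives
$$\sum_l\|\psi_l\|_2^2=\operatorname{tr}\Phi_A\ge\tau\{(\det A)^{-1/2}-o(1)\}-C .$$
The sum in (b) equals
$$\sum_e\langle e,\Phi_Ae\rangle=\sum_l\Big\{\|\psi_l\|_2^2-\|\psi_l-\Pi_1\psi_l\|_2^2-\langle1,\psi_l\rangle^2\Big\}.$$
By the Poincaré inequality, each of the at most $m^2$ middle terms is at most $Cm^{-2}$. The last terms sum to $\langle1,\Phi_A1\rangle\le\langle1,G_D1\rangle\le C$. Since $\tau\to\infty$, this proves (b). The norm bounds follow from the energy estimates for $G_N$ and $G_D$. ∎

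**Lemma S2.** *Use the notation of Part 1 of Section S1.2. For $0\le h\le s\le1$ and $z,q\in\mathbb R^2$, with $A=A(s,z)$,*
$$L(s-h,z+q)\le L(s,z)+p(s,z)\cdot q+\tfrac12q\cdot A^{-1}q-\tfrac h2(\det A)^{-1/2}+C_\delta\big(|q|^3+h^{3/2}\big).$$

*Proof.* Let $p_0=p(s,z)$, $p_1=p(s-h,z+q)$ and $w=p_1-p_0$. Optimality over $B$ gives
$$\{z+\nabla_p\bar U(s,p_0)\}\cdot w\le0\le\{z+q+\nabla_p\bar U(s-h,p_1)\}\cdot w .$$
Subtracting and using uniform concavity, we get $|w|\le C_\delta(|q|+h)$. Next,
$$L(s-h,z+q)-L(s,z)=p_0\cdot q+w\cdot q+w\cdot z+\bar U(s-h,p_1)-\bar U(s,p_0).$$
By Taylor's formula and the first optimality inequality, the right side is at most
$$p_0\cdot q+w\cdot q-\tfrac12w\cdot Aw-h\,\partial_s\bar U(s,p_0)+C_\delta\big(|w|^3+h|w|+h^2\big).$$
To conclude, use $w\cdot q-\frac12w\cdot Aw\le\frac12q\cdot A^{-1}q$, equation (S.1) for $\bar U$, and $h|q|\le|q|^3+h^{3/2}$. ∎

## S4 Auxiliary results for the proofs of Theorems 2 and 3

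**Lemma S3.** *The inequalities (S.10) hold whenever $\kappa\ge3$.*

*Proof.* We work conditionally on $\mathcal H$. Each $T\in\mathcal T_K$ is the image of $\Delta$ under a map $y\mapsto x_T\pm\sqrt\alpha\,y$. Define $g^T$ from this map as in (S.3), and put $d_T=\sqrt{k_T/\alpha}$. Then
$$\langle\nu-Q_K\nu,\,g\mathbf 1_T\rangle=\alpha\,d_T\,\langle\zeta_T,g^T\rangle,\tag{S.16}$$
where $\zeta_T$ has the law considered in Theorem 1, with $k_T$ points and suitable signs. Put $b_T=d_T\sqrt{t_{k_T}}$, with $b_T=0$ when $k_T=0$. We have
$$\sum_T\alpha\,d_T\le\sqrt{2n}=b\,t_\kappa^{-1/2},\qquad \sum_T\alpha\,|b_T-b|\le2b\,\Theta.\tag{S.17}$$
The first bound is the Cauchy–Schwarz inequality. For the second, write $y=k_T/\kappa$, so that $(b_T/b)^2=y+y\log y/\log\kappa$, and recall that $\log\kappa\ge1$. If $y\ge1$, then $1\le b_T/b\le y$. If $y<1$, then $1\ge b_T/b\ge(b_T/b)^2\ge2y-1$.

For the upper bound, let $z$ be a vector field with constant value $z_T$ on each triangle. For $g\in\mathbb G$, (S.16) gives
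$$\langle\nu,g\rangle=b\int_\Omega(\hat fg-z\cdot\nabla g)+\sum_T\alpha\Big\{\int_\Delta bz_T\cdot\nabla g^T+d_T\langle\zeta_T,g^T\rangle\Big\}.$$
Take the supremum separately in each term. By (2.2), the supremum of the term in braces has conditional mean at most
$$\max_{p\in B}\{b\,p\cdot z_T+b_Tu(p)\}+\varepsilon b_T+C_\varepsilon d_T .$$
This bound is immediate when $k_T=0$. Using (S.17), we get
$$\frac{\mathbb E[M_n\mid\mathcal H]}b\le\sup_{g\in\mathbb G}\int_\Omega\{\hat fg-z\cdot Q_K\nabla g+\ell(z)\}+\mathcal E .$$
The set $\mathbb G$ is convex and compact in the uniform norm. The integral is convex and continuous in $z$. It is affine and continuous in $g$, because $\int_T\nabla g$ is a boundary integral. By the minimax theorem (Sion, 1958), its infimum over $z$ and supremum over $g$ commute. Taking the infimum over $z$ therefore turns the first term into $\mathcal L_K^+(\hat f)$.

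For the lower bound, fix $g\in\mathbb G_K$, with gradient $p_T$ on $T$. Let $\varphi$ be any Lipschitz function that vanishes on all edges of $\mathcal T_K$ and satisfies $p_T+\nabla\varphi\in B$ on each $T$. Then $g+\varphi\in\mathrm{Lip}(\Omega)$ and $\|\varphi\|_\infty\le C/K$. Write $D_T$ for the quantity $D$ associated with $\zeta_T$. Optimizing $\varphi$ separately on each triangle and using (S.16),
$$M_n\ge b\int_\Omega\hat fg+\langle\nu-Q_K\nu,g\rangle-\frac{Cb\|\hat f\|_1}K+\sum_{T:\,k_T>0}\alpha\,d_TD_T(p_T).$$
The second term has conditional mean zero. By (2.3) and (S.17), the last has conditional mean at least $b\{\int u(\nabla g)-\mathcal E\}$. Taking the supremum over $g\in\mathbb G_K$ completes the proof. ∎

**Lemma S4.** *The functional $\mathcal L$ is continuous along weakly convergent sequences in $L^2_0$. As $K\to\infty$ through powers of two, $\mathcal L_K^\pm\to\mathcal L$ uniformly on bounded subsets of $L^2_0$.*

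*Proof.* All these functionals are $1$-Lipschitz for the norm $\|f\|_*=\sup_{g\in\mathbb G}\int fg$. Since $\|g-Q_Kg\|_\infty\le C/K$ on $\mathbb G$, we have
$$\|f-Q_Kf\|_*\le C\|f\|_2/K .$$
Thus weakly convergent sequences converge in $\|\cdot\|_*$, and bounded subsets of $L^2_0$ are totally bounded for $\|\cdot\|_*$. This proves the first assertion, and reduces the second to pointwise convergence. Fix $f\in L^2_0$.

The functions $g\mapsto\int\{fg+u(Q_K\nabla g)\}$ are continuous on the compact set $\mathbb G$. The triangulations are nested, so by Jensen's inequality these functions decrease with $K$. By martingale convergence, their limit is $\int\{fg+u(\nabla g)\}$. The maxima of a decreasing sequence of continuous functions on a compact set converge to the supremum of the limit. Hence $\mathcal L_K^+(f)\to\mathcal L(f)$.

Clearly $\mathcal L_K^-\le\mathcal L$. Given $g\in\mathbb G$, extend it to a function on the plane that is $1$-Lipschitz for $\|\cdot\|$, mollify it, and multiply it by a constant slightly below one. Since $u$ is continuous on $B$, this changes $\int\{fg+u(\nabla g)\}$ by an arbitrarily small amount. The new function is smooth, and its gradient lies in a compact subset of $\operatorname{int}B$. Its nodal interpolants on $\mathcal T_K$ converge to it in $W^{1,\infty}(\Omega)$. After centering, they lie in $\mathbb G_K$ for large $K$. Hence $\mathcal L_K^-(f)\to\mathcal L(f)$. ∎
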